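\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\GFF}{\mathrm{GFF}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\PPP}{\mathrm{PPP}}
\newcommand{\ZZ}{\mathrm Z}
\newcommand{\eps}{\epsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{The full extremal process of the sine-Gordon field for $\beta<8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

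\begin{document}
\maketitle

\begin{abstract}
For every $\beta<8\pi$ and every real coupling, we show that the full extremal process of the massive lattice sine-Gordon field on the two-dimensional torus converges, jointly with the field, to a Poisson point process with random intensity $\ZZ^\SG(dx)\otimes e^{-\sqrt{8\pi}h}dh\otimes\nu(d\omega)$. Here $\nu$ is the cluster law of the Gaussian free field and $\ZZ^\SG$ is the critical multiplicative chaos of the continuum sine-Gordon field. Convergence was previously known for $\beta<6\pi$, without the clusters and without the identification of $\ZZ^\SG$. The main step is the continuum limit of the lattice renormalised potential for all $\beta<8\pi$. It yields a coupling to the Gaussian free field with H\"older continuous difference in this whole range.
\end{abstract}

\section{Introduction and main result}

Fix $m>0$, $z\in\R$ and $0<\beta<8\pi$. Let $\Omega=\mathbb T^2$ be the unit torus and, for $1/\eps\in\N$, let $\Omega_\eps=\Omega\cap\eps\Z^2$. The lattice sine-Gordon field $\Phi^{\SG_\eps}$ is the random function on $\Omega_\eps$ with law
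\begin{equation}\label{e:SG}
\nu^{\SG_\eps}(d\varphi)\propto\exp\Big[-\eps^2\sum_{x\in\Omega_\eps}\Big(\tfrac12\varphi_x\big((-\Delta^\eps+m^2)\varphi\big)_x+2z\eps^{-\beta/4\pi}\cos(\sqrt\beta\varphi_x)\Big)\Big]d\varphi,
\end{equation}
where $\Delta^\eps f(x)=\eps^{-2}\sum_{y\sim x}(f(y)-f(x))$. The case $z=0$ is the massive Gaussian free field (GFF). We use the abbreviations
\[
b=\sqrt\beta,\qquad \delta=2-\frac\beta{4\pi},\qquad \alpha=\sqrt{8\pi},\qquad m_\eps=\frac1{\sqrt{2\pi}}\Big(2\log\frac1\eps-\frac34\log\log\frac1\eps\Big).
\]
The effective strength of the interaction at length $\ell$ is $z\ell^\delta$, so $\beta<8\pi$ is the entire subcritical range.

For $\beta<6\pi$, Bauerschmidt and Hofstetter \cite{BH} found the limit law of the centred maximum of $\Phi^{\SG_\eps}$. In the same range, Hofstetter \cite[Theorem 1.1]{H} showed that the positions and heights of the extreme local maxima converge to a Poisson point process (PPP) whose intensity is the product of a random measure on $\Omega$ and $e^{-\alpha h}dh$. We extend this theorem to all $\beta<8\pi$, include the shape of the field around each local maximum, and identify the random measure.

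Fix a sequence $r_\eps\to0$ with $r_\eps/\eps\to\infty$. The \emph{full extremal process} of $\varphi\colon\Omega_\eps\to\R$ is the point measure on $\Omega\times\R\times\R^{\Z^2}$ given by
\begin{equation}\label{e:eta}
\eta_\eps[\varphi]=\sum_{x\in\Omega_\eps}\mathbf 1\Big\{\varphi(x)=\max_{|y-x|\le r_\eps}\varphi(y)\Big\}\,
\boldsymbol\delta_x\otimes\boldsymbol\delta_{\varphi(x)-m_\eps}\otimes\boldsymbol\delta_{(\varphi(x)-\varphi(x+\eps j))_{j\in\Z^2}} .
\end{equation}
A \emph{test function} is a continuous function $f(x,h,\omega)\ge0$ that depends on $x$, $h$ and finitely many coordinates of $\omega$, and has compact support in these variables. Convergence in law of point measures and of fields refers to their pairings with finitely many test functions and smooth functions, respectively.

If $\Phi$ is a random distribution with averages $\Phi_{(\rho)}(x)$ over circles of radius $\rho$, its \emph{critical chaos} is
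\begin{equation}\label{e:chaos}
\ZZ[\Phi](dx)=c_*\lim_{\rho\to0}\sqrt{\log(1/\rho)}\,\rho^2e^{\alpha\Phi_{(\rho)}(x)}dx,
\end{equation}
provided that the limit exists vaguely in probability. The constant $c_*>0$, and the probability measure $\nu$ on $[0,\infty)^{\Z^2}$ in the next statement, are those of the massless GFF; see Theorem~\ref{t:BL}. They do not depend on $\beta$, $z$ or $m$.

\begin{theorem}\label{t:main}
Let $0<\beta<8\pi$, $z\in\R$ and $m>0$. As $\eps\to0$, the pair $(\Phi^{\SG_\eps},\eta_\eps[\Phi^{\SG_\eps}])$ converges in law to a pair $(\Phi^\SG,\eta^\SG)$. The measure $\ZZ^\SG=\ZZ[\Phi^\SG]$ exists, and a.s.\ it is finite and charges every non-empty open set. Conditionally on $\Phi^\SG$,
\begin{equation}
\eta^\SG\sim\PPP\big(\ZZ^\SG(dx)\otimes e^{-\alpha h}dh\otimes\nu(d\omega)\big).
\end{equation}
Moreover, for every $h\in\R$,
\begin{equation}\label{e:max}
\P\Big(\max_{\Omega_\eps}\Phi^{\SG_\eps}-m_\eps\le h\Big)\to\E\exp\big(-\alpha^{-1}e^{-\alpha h}\ZZ^\SG(\Omega)\big).
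\end{equation}
\end{theorem}

To our knowledge, even \eqref{e:max} is new for $6\pi\le\beta<8\pi$. For $\beta<6\pi$, the description of the full process by the critical chaos was predicted in \cite[Remark 1.3]{BH}.

The restriction to $\beta<6\pi$ in \cite{BH,H} comes from the coupling with the GFF used there. Finding a coupling for all $\beta<8\pi$ is posed as a problem below \cite[Theorem 1.2]{BH}. We obtain the following one, in which the index $\eps=0$ refers to the continuum.

\begin{theorem}\label{t:coupling}
Let $0<\beta<8\pi$, $z\in\R$ and $m>0$, and let $\Phi^{\GFF_\eps}$, $\eps\ge0$, be the free fields \eqref{e:GFF}. On an extension of their probability space there are fields $\Phi^{\Delta_\eps}$ such that $\Phi^{\GFF_\eps}+\Phi^{\Delta_\eps}$ has law $\nu^{\SG_\eps}$ for all small $\eps>0$, and
\[
\max_{\Omega_\eps}|\Phi^{\Delta_\eps}-\Phi^{\Delta_0}|\to0\quad\text{in probability}.
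\]
Almost surely, $\Phi^{\Delta_0}\in C^\gamma(\Omega)$ for all $\gamma<2-\beta/4\pi$.
\end{theorem}

Under this coupling, $\Phi^\SG=\Phi^{\GFF_0}+\Phi^{\Delta_0}$ and $\ZZ^\SG=e^{\alpha\Phi^{\Delta_0}}\ZZ[\Phi^{\GFF_0}]$.

As in \cite{BH}, the coupling comes from a stochastic differential equation whose drift is the gradient of the renormalised potential. There, the continuum limit of the drift is obtained from a series expansion that is controlled for $\beta<6\pi$. We use compactness and uniqueness instead. If two subsequential limits agree up to order $\ell^a$ at small lengths $\ell$, we show that they agree up to order $\ell^{a+\delta/2}$. After finitely many such steps they are close enough to be equal.

\section{Existing results and related work}

We first state the Gaussian results on which the proof relies. We then discuss the sine-Gordon field and introduce its renormalised potential.

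\subsection{Extreme values of log-correlated fields}

The centred maximum of the lattice GFF is tight by \cite{BZ} and converges in law by \cite{BDZ}. Biskup and Louidor determined the limit of its local maxima \cite{BL1}, identified the intensity \cite{BL2}, and described the clusters \cite{BL3}. Joint convergence with the field is due to Biskup, Gufler and Louidor \cite{BGL}. Among non-Gaussian Euclidean fields, the maximum is also known to converge for the $P(\phi)_2$ models \cite{BGH} and the Liouville model \cite{HZ}. It is suggested in \cite{BGH} that continuity of the difference field should give access to the full process.

Let $D=(0,1)^2$ and $D_\eps=\{2\eps,3\eps,\dots,1-2\eps\}^2$, both viewed as subsets of $\Omega$. Let $X^\eps$ be the centred Gaussian field that vanishes outside $D_\eps$ and whose covariance is the inverse of $-\Delta^\eps$ on $D_\eps$ with zero boundary values. It is normalised as in \eqref{e:SG}. Let $X^0$ be the corresponding continuum GFF on $D$. Set
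\begin{gather*}
\Gamma_\eps(\lambda)=\{x\in D_\eps\colon X^\eps(x)\ge m_\eps-\lambda\},\\
\cL(\ZZ,f)=\exp\Big(-\int(1-e^{-f(x,h,\omega)})\,\ZZ(dx)\,e^{-\alpha h}dh\,\nu(d\omega)\Big).
\end{gather*}
The fields in the following references are $2X^\eps$, and we have rescaled accordingly.

\begin{theorem}\label{t:BL}
There are $c_*>0$ and a probability measure $\nu$ on $[0,\infty)^{\Z^2}$ such that the following hold.
\begin{enumerate}
\item[(i)] The variables $\max X^\eps-m_\eps$ are tight, and so are $|\Gamma_\eps(\lambda)|$ for each fixed $\lambda$.
\item[(ii)] The measure $\ZZ[X^0]$ exists on $D$ and a.s.\ charges every non-empty open subset of $D$.
\item[(iii)] For every test function $f$ whose $x$-support is a compact subset of $D$,
\[
\E e^{-\avg{\eta_\eps[X^\eps],f}}\to\E\,\cL(\ZZ[X^0],f).
\]
\end{enumerate}
\end{theorem}

Part (i) follows from \cite{BZ} and \cite[Theorem 1.2]{DZ}. The existence in (ii) is due to \cite{DRSV,JS}. The remaining assertions are \cite[Theorem 2.1]{BL3} combined with \cite[Theorems 2.1 and 2.9]{BL2}. For the formulation with circle averages, see \cite[Section 2]{BGL}.

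\subsection{The sine-Gordon field and its renormalised potential}\label{s:flow}

Ultraviolet stability for $\beta<8\pi$ goes back to \cite{NRS}; see also \cite{DH}. Pelai\v c \cite{P} constructed the massive finite-volume measure for all $\beta<8\pi$ and all real couplings. Bonnefont, Rajam\"aki and Vargas \cite{BRV} gave a martingale construction in this range for a general class of covariances with a white noise cutoff. Meyer \cite{M} gave a construction by forward-backward stochastic equations for $\beta<\frac67\,8\pi$. Radu \cite{R} proved a log-Sobolev inequality for \eqref{e:SG}, uniformly in $\eps$, for all $\beta<8\pi$. His estimates are the closest to ours, and we return to them below. We prove the convergence of the lattice measures directly and do not compare different regularisations.

Put $\Omega_0=\Omega$. For $\eps>0$ we write $\int f=\eps^2\sum_{\Omega_\eps}f$. Kernels, and gradients $\nabla$ in the field, are taken with respect to $\avg{f,g}=\int fg$. Spatial derivatives are denoted by $\partial$. On the lattice, $|\partial f|(x)=\eps^{-1}\max_{y\sim x}|f(y)-f(x)|$, and similarly for iterated differences. We write $\|f\|$ for the supremum norm, and
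\[
|f|_\ell=|f|+\ell|\partial f|,\qquad M_\ell f(x)=\sup_ye^{-|x-y|/\ell}|f(y)|,\qquad f^*_\ell=M_\ell|f|_\ell .
\]
Note that $M_\ell M_\ell=M_\ell$. Constants $C$ may depend on $\beta,z,m$ and on fixed exponents, but not on $\eps$, scales or fields unless indicated. A function $F$ of the field is called \emph{periodic} if $F(\varphi+2\pi/b)=F(\varphi)$. In that case $\bar F(\varphi)$ is the average of $F(\varphi+c)$ over the constants $c\in[0,2\pi/b]$.

For $\eps\ge0$ let
\[
A=-\Delta^\eps+m^2,\quad p_t=e^{t\Delta^\eps},\quad \dot c_t=e^{-tA},\quad q_t=\dot c_{t/2},\quad c_t=\int_0^t\dot c_u\,du,\quad \ell_t=\sqrt t\vee\eps .
\]
For $t\le1$ and $\ell\ge\ell_t>0$ we have the standard heat kernel bounds
\begin{equation}\label{e:hk}
|\partial^kp_t(x,y)|\le C_k\ell_t^{-2-k}e^{-2|x-y|/\ell_t},\qquad |\partial^kp_tf|\le C_k\ell_t^{-k}M_\ell f .
\end{equation}
The first follows by shifting the Fourier contour by $3/\ell_t$ and periodising, and it implies the second. For $\eps>0$ and $t\le1$ we also have $c_t(0,0)=\frac1{2\pi}\log(\ell_t/\eps)+O(1)$, where the last term converges as $\eps\to0$ for fixed $t>0$; see \cite[Section 2.4]{BH}. Hence
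\begin{equation}\label{e:zt}
z_t=z\eps^{-\beta/4\pi}e^{-\beta c_t(0,0)/2}\quad\text{satisfies}\quad|z_t|\le C\ell_t^{\delta-2},
\end{equation}
and $z_t$ has a limit as $\eps\to0$ for each $t\in(0,1]$.

Let $W=W^0$ be a cylindrical Brownian motion in $L^2(\Omega)$, and let $W^\eps_t(x)$ be the average of $W_t$ over the lattice cell centred at $x$. We realise all massive free fields as
\begin{equation}\label{e:GFF}
\Phi^{\GFF_\eps}=\int_0^\infty q_u\,dW^\eps_u,\qquad\eps\ge0 .
\end{equation}
The multiplier of $-\Delta^\eps$ at a frequency $k$ of $\Omega_\eps$ is comparable to $|k|^2$ and tends to $|k|^2$. So each Fourier coefficient of \eqref{e:GFF}, and of the similar Wiener integrals below, converges in $L^2(\P)$ as $\eps\to0$. The pairings of \eqref{e:GFF} with smooth functions converge as well.

For $\eps>0$, let $v_0(\varphi)=2z_0\int\cos(b\varphi)$. The renormalised potential and the Polchinski semigroup are
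\[
e^{-v_t}=\EE_{c_t}e^{-v_0},\qquad \PP_{s,t}F=e^{v_t}\EE_{c_t-c_s}(e^{-v_s}F),
\]
where $\EE_c$ is convolution with the centred Gaussian measure of covariance $c$. The function $v_t$ is smooth, even, translation invariant, and $2\pi/b$-periodic in every coordinate. Let $\LL_t=\frac12\tr(\dot c_t\He)-\avg{\dot c_t\nabla v_t,\nabla}$. Differentiation gives
\begin{gather}
\partial_tv_t=\tfrac12\tr(\dot c_t\He v_t)-\tfrac12\int(q_t\nabla v_t)^2,\label{e:polch}\\
\partial_t\PP_{s,t}=\LL_t\PP_{s,t},\qquad\partial_s\PP_{s,t}=-\PP_{s,t}\LL_s .\label{e:semigroup}
\end{gather}
By It\^o's formula, the solution of
\begin{equation}\label{e:sde0}
\Phi_r=\varphi+\int_r^tq_u\,dW^\eps_u-\int_r^t\dot c_u\nabla v_u(\Phi_u)\,du,\qquad 0\le r\le t,
\end{equation}
satisfies $\E F(\Phi_r)=\PP_{r,t}F(\varphi)$. These finite-dimensional identities hold for every $\beta$; see \cite{BB,BBD,BH}.

\begin{theorem}\label{t:hess}
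There is $T\in(0,1/16]$ such that, for $0<\eps^2\le T$, $0\le t\le T$ and all $\varphi,f,g$,
\begin{equation}\label{e:hess}
|\avg{f,\He v_t(\varphi)g}|\le C\ell_t^{\delta-2}\int|f|_{\ell_t}\,g^*_{\ell_t}.
\end{equation}
If also $t\ge\eps^2$, then
\begin{equation}\label{e:stab}
|v_t(\varphi)-v_t(0)|\le Ct^{\delta/2}\big(t^{-1}+\avg{\varphi,A(1+tA)^2\varphi}\big).
\end{equation}
\end{theorem}

Field-uniform Hessian bounds for all $\beta<8\pi$ are due to Radu \cite[Proposition 2.1 and Section 3]{R}, who states them for the smoothed potential $v_t(q_t\,\cdot)$. Theorem~\ref{t:hess} is a variant without the smoothing. We need this variant because $q_t^{-1}$ maps a typical field at scale $t$ to one as rough as the GFF. Appendix~\ref{a:hess} gives a complete proof by a different argument.

\section{Proof of the main theorem}

In this section we deduce Theorem~\ref{t:main} from Theorem~\ref{t:coupling}, whose proof is postponed to Section~\ref{s:coupling}. We work with $\Phi^{\SG_\eps}=\Phi^{\GFF_\eps}+\Phi^{\Delta_\eps}$ and $\Phi^\SG=\Phi^{\SG_0}$. The two summands are dependent. In \cite{H} this is handled by removing the small scales of $\Phi^{\Delta_\eps}$. We show instead that the Gaussian extremal process converges stably, which permits dependent continuous perturbations.

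\subsection{Comparison with the Dirichlet free field}

We need two lemmas, which are proved in Section~\ref{s:lemmas}. Let $\mathcal N$ be the linear span of the variables $\avg{W_t,e}$, where $t\ge0$ and $e$ is a real trigonometric polynomial. Locally uniform convergence of lattice functions refers to the maximum over the lattice points of a compact set.

\begin{lemma}\label{l:dirichlet}
The fields $X^\eps$, $\eps\ge0$, can be realised as linear functions of $W$ such that:
\begin{enumerate}
\item[(a)] $\Phi^{\GFF_0}-X^0$ is continuous on $D$, and $\Phi^{\GFF_\eps}-X^\eps$ converges to it locally uniformly on $D$, in probability;
\item[(b)] for $N\in\mathcal N$, the functions $k^\eps=\E[NX^\eps]$ converge locally uniformly on $D$ to $k^0=\E[NX^0]$, which is continuous.
\end{enumerate}
\end{lemma}

For a function $Y$ write $f_Y(x,h,\omega)=f(x,h+Y(x),\omega)$.

\begin{lemma}\label{l:perturb}
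Let $Y^\eps$ be random lattice functions, with arbitrary dependence on $X^\eps$, that converge locally uniformly on $D$, in probability, to a continuous function $Y$. If $f$ is a test function with compact $x$-support in $D$, then
\[
\avg{\eta_\eps[X^\eps+Y^\eps],f}-\avg{\eta_\eps[X^\eps],f_Y}\to0\quad\text{in probability}.
\]
\end{lemma}

\subsection{The Poisson limit: proof of Theorem~\ref{t:main}}

For continuous $Y$, the definition \eqref{e:chaos} and a change of variables in $h$ give
\begin{equation}\label{e:shift}
\ZZ[X^0+Y]=e^{\alpha Y}\ZZ[X^0],\qquad \cL(\ZZ[X^0],f_Y)=\cL(\ZZ[X^0+Y],f).
\end{equation}
In particular, $\ZZ[\Phi^{\GFF_0}]$ exists on $D$. By stationarity it exists on every translate of $D$, and so on $\Omega$. By Fubini's theorem it gives no mass to almost every translate of $\partial D=\Omega\setminus D$. By stationarity it then a.s.\ gives no mass to $\partial D$. Thus $\ZZ^\SG=e^{\alpha\Phi^{\Delta_0}}\ZZ[\Phi^{\GFF_0}]$ exists, is finite, charges every non-empty open set, and vanishes on $\partial D$.

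We shall prove that, for every bounded random variable $U$ and every test function $f$,
\begin{equation}\label{e:goal}
\E\big[Ue^{-\avg{\eta_\eps[\Phi^{\SG_\eps}],f}}\big]\to\E\big[U\cL(\ZZ^\SG,f)\big].
\end{equation}
The pairings of $\Phi^{\SG_\eps}$ with smooth functions converge in probability. Hence \eqref{e:goal} gives the joint convergence and the conditional Poisson law. Until the third step, $f$ has compact $x$-support in $D$.

\medskip\noindent\emph{Step 1: stable convergence for $X^\eps$.}
We use a Cameron--Martin shift, a device that also underlies the joint Laplace transform in \cite[Section 2]{BGL}. For $N\in\mathcal N$, Lemmas~\ref{l:dirichlet}(b) and~\ref{l:perturb}, Theorem~\ref{t:BL}(iii) and \eqref{e:shift} give
\begin{align*}
\E\big[e^Ne^{-\avg{\eta_\eps[X^\eps],f}}\big]&=\E[e^N]\;\E e^{-\avg{\eta_\eps[X^\eps+k^\eps],f}}\\
&\to\E[e^N]\;\E\,\cL(\ZZ[X^0+k^0],f)=\E\big[e^N\cL(\ZZ[X^0],f)\big].
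\end{align*}
The variables $e^N$ span a dense subspace of $L^1(\sigma(W))$. The other factors are $W$-measurable and bounded by one. After conditioning $U$ on $W$, we conclude that
\begin{equation}\label{e:stable}
\E\big[Ue^{-\avg{\eta_\eps[X^\eps],f}}\big]\to\E\big[U\cL(\ZZ[X^0],f)\big].
\end{equation}

\medskip\noindent\emph{Step 2: the random perturbation.}
By Theorem~\ref{t:coupling} and Lemma~\ref{l:dirichlet}(a), the fields $Y^\eps=\Phi^{\SG_\eps}-X^\eps$ satisfy the assumption of Lemma~\ref{l:perturb}, with $Y=\Phi^\SG-X^0$. If $Y'$ is a random continuous function on $D$ with finitely many possible values, then \eqref{e:stable} holds with $f_{Y'}$ in place of $f$. Indeed, the indicators of these values can be absorbed into $U$.

By separability, $Y$ is a locally uniform limit in probability of such $Y'$. Since $f$ is uniformly continuous and $|\Gamma_\eps(\lambda)|$ is tight, $\avg{\eta_\eps[X^\eps],f_Y-f_{Y'}}$ tends to zero in probability when first $\eps\to0$ and then $Y'\to Y$. Hence \eqref{e:stable} holds for $f_Y$. Lemma~\ref{l:perturb} and \eqref{e:shift} now give \eqref{e:goal}.

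\medskip\noindent\emph{Step 3: the whole torus.}
Let $\Gamma^\SG_\eps(\lambda)=\{x\colon\Phi^{\SG_\eps}(x)\ge m_\eps-\lambda\}$. On $[1/4,3/4]^2$, the size of this set and the maximum of $(\Phi^{\SG_\eps}-m_\eps)_+$ are tight. This follows from Theorem~\ref{t:BL}(i) and the convergence of $Y^\eps$. A bounded number of lattice translates of this square cover $\Omega$, and $\nu^{\SG_\eps}$ is translation invariant. So both quantities are tight on $\Omega_\eps$. Averaging over lattice translations gives
\[
\P\big(\operatorname{dist}(\Gamma^\SG_\eps(\lambda),\partial D)\le\kappa\big)\le\P\big(|\Gamma^\SG_\eps(\lambda)|>n\big)+Cn(\kappa+\eps).
\]
We may therefore cut off a general test function in the $\kappa$-neighbourhood of $\partial D$ and let $\kappa\to0$. As $\ZZ^\SG(\partial D)=0$, this proves \eqref{e:goal} in general.

Finally, the probability that $\eta_\eps[\Phi^{\SG_\eps}]$ has no point with height in $(h,h']$ converges to the corresponding probability for $\eta^\SG$. Upper tightness of the maximum allows $h'\to\infty$, and \eqref{e:max} follows.\qed

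\subsection{Continuous perturbations: proof of Lemmas~\ref{l:dirichlet} and~\ref{l:perturb}}\label{s:lemmas}

\begin{proof}[Proof of Lemma~\ref{l:dirichlet}]
Let $\Pi$ be the projection onto functions of mean zero, and let $\Phi^{\circ,\eps}=\int_0^\infty p_{u/2}\Pi\,dW^\eps_u$ be the massless GFF on the torus. Since $\int_0^\infty e^{-u\lambda}(1-e^{-m^2u/2})^2du\le C\lambda^{-3}$, the $k$-th Fourier coefficient of $\Phi^{\GFF_\eps}-\Phi^{\circ,\eps}$ has standard deviation $O((1+|k|)^{-3})$. This is summable, so the difference converges uniformly, in probability, to a continuous function.

Let $B^\eps$ agree with $\Phi^{\circ,\eps}$ outside $D_\eps$ and be discrete harmonic in $D_\eps$. Set $X^\eps=\Phi^{\circ,\eps}-B^\eps$. This is the orthogonal projection, for the Dirichlet form, onto functions vanishing outside $D_\eps$. So $X^\eps$ has the required law.

We have $B^\eps(x)=\sum_y\mu^\eps_x(y)\Phi^{\circ,\eps}(y)$, where $\mu_x^\eps$ is harmonic measure. For $x$ in a compact set $K\subset D$, comparison with a half-plane gives $\mu^\eps_x(y)\le C_K\eps$. Let $\mu$ be the restriction of $\mu_x^\eps$ to a horizontal side. Then $|\hat\mu(k)|$ depends only on $k_1$, and $\sum_{k_1}|\hat\mu(k)|^2=\eps^{-1}\sum_y\mu(y)^2\le C_K$. Hence
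\[
\sum_{|k|>n}|k|^{-2}|\hat\mu(k)|^2\le C_K/n,
\]
and likewise for the vertical sides. So the frequencies $|k|>n$ contribute at most $C_K/n$ to the variance of $B^\eps(x)$.

If $x_\eps\to x\in D$, then $\mu^\eps_{x_\eps}$ converges weakly to harmonic measure from $x$. Therefore $B^\eps(x_\eps)$ converges in $L^2(\P)$ to a limit $B^0(x)$. The interior estimates for discrete harmonic functions give
\[
\E\max_K(|B^\eps|+|\partial B^\eps|)\le C_K\,\E\int_{K'}|B^\eps|\le C_K',
\]
where $K'\subset D$ is a compact neighbourhood of $K$. Thus $B^0$ has a continuous version, and $B^\eps\to B^0$ locally uniformly in probability. The field $X^0=\Phi^{\circ,0}-B^0$ is the limit of $X^\eps$, so it is the continuum GFF on $D$. This proves (a).

For (b), the function $\E[N\Phi^{\circ,\eps}]$ involves a fixed finite set of frequencies and converges uniformly. Also $\E[NB^\eps(x_\eps)]\to\E[NB^0(x)]$ whenever $x_\eps\to x\in D$, which implies locally uniform convergence to a continuous limit.
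\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:perturb}]
We first exclude near ties. We claim that, for every $\lambda$,
\begin{equation}\label{e:gap}
\lim_{\kappa\to0}\limsup_{\eps\to0}\P\big(\exists x\ne y\in\Gamma_\eps(\lambda)\colon|X^\eps(x)-X^\eps(y)|\le\kappa\big)=0 .
\end{equation}
Given all other values, $X^\eps(x)$ is Gaussian with variance $1/4$. Its conditional density at any $a\in\R$ is therefore at most $C$ times the conditional probability of $X^\eps(x)\ge a-1$. The event $E_x=\{|\Gamma_\eps(\lambda+1)\setminus\{x\}|\le n\}$ is determined by the other values, so
\begin{multline*}
\P\big(E_x,\ x\in\Gamma_\eps(\lambda),\ \exists y\in\Gamma_\eps(\lambda)\setminus\{x\}\colon|X^\eps(x)-X^\eps(y)|\le\kappa\big)\\
\le Cn\kappa\,\P\big(E_x,\ x\in\Gamma_\eps(\lambda+1)\big).
\end{multline*}
At most $n+1$ of the events on the right occur simultaneously. The probability in \eqref{e:gap} is thus at most $\P(|\Gamma_\eps(\lambda+1)|>n)+Cn(n+1)\kappa$, and Theorem~\ref{t:BL}(i) proves the claim.

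Let $K\subset D$ be a compact neighbourhood of the $x$-support of $f$. Choose $\lambda$ so large that $f$ vanishes for $h\le-\lambda$ and that, with probability close to one, $|Y|,|Y^\eps|\le\lambda$ on $K$. On this event, a point $x$ that contributes to either sum in the lemma lies in $\Gamma_\eps(2\lambda)$. If $|y-x|\le r_\eps$ and one of the fields $X^\eps$, $X^\eps+Y^\eps$ is at least as large at $y$ as at $x$, then $y\in\Gamma_\eps(4\lambda)$.

The oscillation of $Y^\eps$ over distances $r_\eps$ in $K$ tends to zero in probability. By \eqref{e:gap}, with probability tending to one the two fields order all such pairs $x,y$ in the same way. Both sums then run over the same set of at most $|\Gamma_\eps(2\lambda)|$ points. The relevant arguments of $f$ in corresponding terms differ by $o(1)$. Uniform continuity of $f$ completes the proof.
\end{proof}

\section{Coupling with the Gaussian free field for $\beta<8\pi$}\label{s:coupling}

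We first rewrite \eqref{e:sde0} in variables for which all estimates hold in the supremum norm. Theorem~\ref{t:coupling} is then reduced to the convergence of the renormalised potential. Throughout, $\eps^2\le T$ and $[\psi]=1+\|\psi\|$. We write $\psi^\eps\to\psi$ if $\psi\in C(\Omega)$ and $\max_{\Omega_\eps}|\psi^\eps-\psi|\to0$.

\subsection{Scale decomposition and a priori bounds}

For $\eps\ge0$, $0\le r\le T$ with $\ell_r>0$, and $r\le t\le\infty$, set
\[
q_{r,u}=e^{-m^2u/2}p_{u/2-r/4},\qquad\xi_{r,t}=\int_r^tq_{r,u}\,dW^\eps_u .
\]
Then $p_{r/4}\xi_{r,t}$ has covariance $c_t-c_r$. For $r\le t\le T$ define
\[
S_{r,t}F(\psi)=\E F(p_{(t-r)/4}\psi+\xi_{r,t}),
\]
so that $S_{r,t}=S_{u,t}S_{r,u}$ for $r\le u\le t$.

By Fourier expansion, $\xi_{r,t}(x)$ and $\ell_r\partial\xi_{r,t}(x)$ have variance $O(\log(1/\ell_r))$. The Sobolev inequality on boxes of side $\ell$ gives $\|\xi\|^n\le C_n\ell^{-2}\int|\xi|_\ell^n$ for $n>2$. Taking $n$ large, we obtain
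\begin{equation}\label{e:xi}
\E[\xi_{r,t}]^n\le C_{n,\kappa}\,\ell_r^{-\kappa}\qquad\text{for all }n,\kappa>0,
\end{equation}
where the power is inside the expectation. For fixed $r>0$, the Fourier coefficients decay rapidly, uniformly in $\eps$. So $\xi^\eps_{r,t}\to\xi^0_{r,t}$ in every $L^n(\P)$. Also $p_t^\eps\psi^\eps\to p^0_t\psi$ whenever $\psi^\eps\to\psi$.

For $\eps>0$ and $t\le T$ define
\[
w_t(\psi)=v_t(p_{t/4}\psi)-v_t(0),\qquad g_t(\psi)=\ell_t^2\,q_t(\nabla v_t)(p_{t/4}\psi).
\]
Both are periodic, $w_t$ is even, and $g_t$ is odd. By \eqref{e:hess} and \eqref{e:hk},
\begin{align}
|g_t(\psi)-g_t(\psi')|&\le C\ell_t^\delta\,M_{\ell_t}(\psi-\psi'),\label{e:lip}\\
|\avg{f,\He w_t(\psi)f'}|&\le C\ell_t^{\delta-2}\|f\|\|f'\|.\label{e:hessw}
\end{align}
The definition of $v_t$ gives
\begin{equation}\label{e:ratio}
e^{-w_t(\psi)}=\frac{S_{r,t}e^{-w_r}(\psi)}{S_{r,t}e^{-w_r}(0)} .
\end{equation}
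After decreasing $T$, we have for fixed $0<r\le T$, $r\le t\le\infty$ and $\lambda>0$,
\begin{equation}\label{e:ui}
\sup_{0<\eps^2\le r}\ \sup_{\|\psi\|\le\lambda}\E\exp\big(2|w_r(\psi+\xi_{r,t})|\big)<\infty .
\end{equation}
Indeed, $c_t-c_r\le A^{-1}e^{-rA}$, and $(1+rA)^2e^{-rA}$ has operator norm at most $2$ and trace at most $C/r$. Thus \eqref{e:stab} reduces \eqref{e:ui} to a convergent Gaussian integral once $CT^{\delta/2}$ is small.

In the variables $\Psi_r=p_{r/4}^{-1}\Phi_r$, equation \eqref{e:sde0} becomes
\begin{equation}\label{e:sde}
\Psi_r=p_{(t-r)/4}\psi+\xi_{r,t}-\int_r^t\ell_u^{-2}q_{r,u}\,g_u(\Psi_u)\,du .
\end{equation}
The operators $q_{r,u}$ contract the supremum norm. Moreover $\|g_u(\psi)\|\le C\ell_u^\delta\|\psi\|$, and $\ell_u^{\delta-2}\le u^{\delta/2-1}$ is integrable. Minkowski's and Gronwall's inequalities together with \eqref{e:xi} give
\begin{equation}\label{e:moment}
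\frac{S_{r,t}(e^{-w_r}[\,\cdot\,]^n)(\psi)}{S_{r,t}e^{-w_r}(\psi)}=\E\big([\Psi_r]^n\big)\le C_{n,\kappa}\,\ell_r^{-\kappa}[\psi]^n .
\end{equation}

The next proposition is the main step. Its proof is given in Section~\ref{s:limit}.

\begin{proposition}\label{p:limit}
For each $t\in(0,T]$ there are $w^0_t\colon C(\Omega)\to\R$ and $g^0_t\colon C(\Omega)\to C(\Omega)$ such that $w^\eps_t(\psi^\eps)\to w^0_t(\psi)$ and $g^\eps_t(\psi^\eps)\to g^0_t(\psi)$ whenever $\psi^\eps\to\psi$.
\end{proposition}

\subsection{Construction of the coupling: proof of Theorem~\ref{t:coupling}}

For $\eps\ge0$, let $\Psi^\eps_T$ have density proportional to $e^{-w^\eps_T}$ with respect to the law of $\xi^\eps_{T,\infty}$. By Proposition~\ref{p:limit} and \eqref{e:ui}, these laws converge weakly on $C(\Omega)$ after bilinear interpolation. By Skorokhod's theorem we can realise the family $(\Psi^\eps_T)_\eps$ independently of $W$, with $\Psi_T^\eps\to\Psi^0_T$ a.s. All expectations in this proof are conditional on this family, and constants may depend on $\sup_\eps\|\Psi_T^\eps\|$.

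Solve \eqref{e:sde} with $t=T$ and $\psi=\Psi_T^\eps$. The bound \eqref{e:lip} passes to the limit. So for $\eps=0$ Picard iteration gives a solution on $(0,T]$, and it obeys the moment bound in \eqref{e:moment}. Define, for $\eps\ge0$,
\begin{equation}\label{e:Delta}
\Phi^{\Delta_\eps}=p_{T/4}(\Psi^\eps_T-\xi^\eps_{T,\infty})-\int_0^T\ell_u^{-2}q_u\,g^\eps_u(\Psi^\eps_u)\,du .
\end{equation}
For $\eps>0$ we have $\Phi^{\GFF_\eps}+\Phi^{\Delta_\eps}=\Psi_0^\eps$. The field $p_{T/4}\Psi^\eps_T$ has density proportional to $e^{-v_T}$ with respect to the Gaussian measure of covariance $c_\infty-c_T$. By the definition of $\PP_{0,T}$, the unconditional law of $\Psi_0^\eps$ is $\nu^{\SG_\eps}$.

Let $d(r)=\limsup_{\eps\to0}\E\max_{\Omega_\eps}|\Psi^\eps_r-\Psi^0_r|$, which is bounded on compact subsets of $(0,T]$. Subtract the two equations \eqref{e:sde} and insert $g_u^\eps(\Psi_u^0)$. Proposition~\ref{p:limit}, dominated convergence and \eqref{e:lip} give
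\[
d(r)\le C\int_r^Tu^{\delta/2-1}d(u)\,du .
\]
Hence $d=0$, and the integrand in \eqref{e:Delta} converges for each $u>0$. Its expected supremum norm is at most $Cu^{(\delta-\kappa)/2-1}$, uniformly in $\eps$. Taking $\kappa<\delta$, we obtain $\Phi^{\Delta_\eps}\to\Phi^{\Delta_0}$ in probability.

For $\eps=0$ we have $\|q_uf\|_{C^\gamma}\le Cu^{-\gamma/2}\|f\|$. So the expected $C^\gamma$ norm of the integrand is at most $Cu^{(\delta-\gamma-\kappa)/2-1}$. This is integrable for $\gamma<\delta$ and small $\kappa$. The first term in \eqref{e:Delta} is smooth.\qed

\subsection{Convergence of the renormalised potential: proof of Proposition~\ref{p:limit}}\label{s:limit}

The proof uses the following lemma, which is proved in Section~\ref{s:average}. Up to a small loss, it says that Gaussian averaging flattens every even periodic local function as fast as it flattens $\cos(b\varphi(x))$. The small factor $\ell^a$ is assumed only for the size of the function, not for its Lipschitz constant. This allows us to iterate without losing derivatives.

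\begin{lemma}\label{l:average}
Let $\eps\ge0$, $0\le r\le t\le T$, $\ell=\ell_r>0$, $x\in\Omega_\eps$ and $a,n\ge0$. Let $F\colon C(\Omega_\eps)\to\R$ be even and periodic, with
\[
|F(\psi)|\le\ell^a[\psi]^n,\qquad|F(\psi)-F(\psi')|\le([\psi]+[\psi'])\,M_\ell(\psi-\psi')(x).
\]
Then, for every $\kappa>0$,
\[
|S_{r,t}F(\psi)-S_{r,t}F(0)|\le C_{a,n,\kappa}\,\ell^{a-\kappa}(\ell/\ell_t)^{2-\delta}[\psi]^{n+2}.
\]
\end{lemma}

We also use a consequence of the Cameron--Martin formula. If $\xi$ is Gaussian, $k$ has Cameron--Martin norm $\|k\|_\xi$, and $F$ has polynomial growth, then
\begin{equation}\label{e:CM}
\big|\partial_\lambda^j\,\E F(\xi+\lambda k)\big|\le\sqrt{j!}\,\|k\|_\xi^j\,\big(\E F(\xi+\lambda k)^2\big)^{1/2},\qquad j=1,2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:limit}]
\emph{Step 1: subsequential limits.}
Regard $w^\eps_t$ as a function on $C(\Omega)$ by restriction to the lattice. It vanishes at $0$ together with its gradient. By \eqref{e:hessw}, it is Lipschitz on bounded sets, uniformly in $\eps$. Since $C(\Omega)$ is separable, every sequence $\eps\to0$ has a subsequence along which $w^\eps_{T/j}$ converges for all $j\in\N$, in the sense of the proposition. By \eqref{e:ratio} and \eqref{e:ui}, $w^\eps_t$ then converges for all $t\in(0,T]$.

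For $t\ge\eps^2$ we have
\begin{equation}\label{e:gw}
g_t(\psi)(x)=\partial_\lambda w_t(\psi+\lambda f_{t,x})\big|_{\lambda=0},\qquad f_{t,x}=te^{-m^2t/2}p_{t/4}(x,\cdot).
\end{equation}
Here $\|f_{t,x}\|\le C$, and $f^\eps_{t,x_\eps}\to f^0_{t,x}$ if $x_\eps\to x$. By \eqref{e:hessw}, difference quotients approximate this derivative uniformly in $\eps$. So $g^\eps_t(\psi^\eps)(x_\eps)$ converges whenever $\psi^\eps\to\psi$ and $x_\eps\to x$, and $g_t^\eps$ converges in the stated sense. The limits are periodic, have the same parities, and satisfy \eqref{e:lip}, \eqref{e:ratio} and \eqref{e:gw}. By Fatou's lemma they satisfy the bound on the quotient in \eqref{e:moment}. It remains to show that they do not depend on the subsequence.

\medskip\noindent\emph{Step 2: an equation for the limits.}
Put $F_{r,y}(\psi)=g_r(\psi)(y)^2$. Duhamel's formula for \eqref{e:polch} reads
\begin{equation}\label{e:duhamel}
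w_t(\psi)=2z_t\int\big(\cos(bp_{t/4}\psi)-1\big)-\frac12\int_0^t\frac{dr}{\ell_r^4}\int dy\,\big(S_{r,t}F_{r,y}(\psi)-S_{r,t}F_{r,y}(0)\big).
\end{equation}
By \eqref{e:lip}, Lemma~\ref{l:average} applies to $F_{r,y}/C$ with $a=2\delta$ and $n=2$. For fixed $t$ and $\psi$, the $r$-integrand is therefore $O(\ell_r^{\delta-\kappa-2})$. This is $O(r^{(\delta-\kappa)/2-1})$ uniformly in $\eps$. By dominated convergence, every subsequential limit satisfies \eqref{e:duhamel} with $\eps=0$. The first term on the right is the same for all limits.

\medskip\noindent\emph{Step 3: improving the order of agreement.}
Let $(w,g)$ and $(\tilde w,\tilde g)$ be two limits. From now on $\eps=0$ and $\ell_r=\sqrt r$. Suppose that, for some $a\ge\delta$ and $n\ge1$,
\begin{equation}\label{e:agree}
\|g_r(\psi)-\tilde g_r(\psi)\|\le C\ell_r^a[\psi]^n\qquad\text{for all }r\in(0,T],\ \psi\in C(\Omega).
\end{equation}
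By \eqref{e:lip} this holds with $(a,n)=(\delta,1)$. We show that it then holds with $(a+\delta/2,n+3)$.

Let $\kappa=\delta/6$. Fix $r<t$ and $y$, and put
\[
F=F_{r,y}-\tilde F_{r,y},\qquad J_u=S_{r,u}F-S_{r,u}F(0).
\]
Lemma~\ref{l:average} applies to $F/C$ with exponents $(a+\delta,n+1)$, so
\begin{equation}\label{e:J}
|J_u(\psi)|\le C\ell_r^{a+2-\kappa}\ell_u^{\delta-2}[\psi]^{n+3},\qquad r\le u\le T .
\end{equation}
Inserting this in the difference of the two equations \eqref{e:duhamel} gives
\begin{equation}\label{e:wdiff}
|w_t(\psi)-\tilde w_t(\psi)|\le C\ell_t^{a+\delta-2-\kappa}[\psi]^{n+3}.
\end{equation}

To estimate $g_t-\tilde g_t$, we bound $Q=\lambda^{-1}|J_t(\psi+\lambda f_{t,x})-J_t(\psi)|$, for $0<\lambda\le1$, in two ways and interpolate. A similar interpolation between spatial decay and decay in the scale is used in \cite{R}.

First, $|p_{(t-r)/4}f_{t,x}|\le Ce^{-|x-\cdot|/\ell_t}$. The Lipschitz bound on $F$ and \eqref{e:xi} therefore give
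\begin{equation}\label{e:Q1}
Q\le C\ell_r^{-\kappa}e^{-|x-y|/\ell_t}[\psi].
\end{equation}
Second, let $u=r\vee(t/2)$. Then $J_t-S_{u,t}J_u$ is constant. The squared Cameron--Martin norm of $p_{(t-u)/4}f_{t,x}$ for $\xi_{u,t}$ equals
\[
t^2\avg{q_t(x,\cdot),(c_t-c_u)^{-1}q_t(x,\cdot)}=t^2\tr\frac{A}{e^{(t-u)A}-1}\le\frac{Ct^2}{(t-u)^2}.
\]
As $t-u\ge(t-r)/2$, the bounds \eqref{e:CM}, \eqref{e:J} and \eqref{e:xi} give
\begin{equation}\label{e:Q2}
Q\le C\,\frac t{t-r}\,\ell_r^{a+2-2\kappa}\ell_t^{\delta-2}[\psi]^{n+3}.
\end{equation}

Take the geometric mean of \eqref{e:Q1} and \eqref{e:Q2} with weights $\vartheta=\kappa/(a+2)$ and $1-\vartheta$. This yields
\[
Q\le Ce^{-\vartheta|x-y|/\ell_t}\Big(\frac t{t-r}\Big)^{1-\vartheta}\ell_r^{a+2-3\kappa}\ell_t^{\delta-2}[\psi]^{n+3}.
\]
The integral of the right side against $\ell_r^{-4}dr\,dy$ is at most $C\ell_t^{a+\delta-3\kappa}[\psi]^{n+3}$. By \eqref{e:duhamel} and \eqref{e:gw}, letting $\lambda\to0$ proves \eqref{e:agree} with $(a+\delta/2,n+3)$.

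\medskip\noindent\emph{Step 4: uniqueness.}
After finitely many applications of Step 3, \eqref{e:wdiff} gives $|w_r(\psi)-\tilde w_r(\psi)|\le C\ell_r[\psi]^n$ for some $n$ and all $r\le T$. By Jensen's inequality and \eqref{e:moment},
\[
\log\frac{S_{r,t}e^{-w_r}(\psi)}{S_{r,t}e^{-\tilde w_r}(\psi)}\le\frac{S_{r,t}\big(e^{-w_r}(\tilde w_r-w_r)\big)(\psi)}{S_{r,t}e^{-w_r}(\psi)}\le C\ell_r^{1/2}[\psi]^n .
\]
The same holds with $w$ and $\tilde w$ exchanged. Letting $r\to0$ in \eqref{e:ratio} shows that $w_t=\tilde w_t$. Then $g_t=\tilde g_t$ by \eqref{e:gw}.
\end{proof}

\subsection{Gaussian averages of periodic functions: proof of Lemma~\ref{l:average}}\label{s:average}

The squared Cameron--Martin norm of $p_{r/2}f$ for the covariance $c_t-c_r$, or equivalently of $p_{r/4}f$ for $\xi_{r,t}$, is
\begin{equation}\label{e:energy}
\cE_{r,t}(f)=e^{m^2r}\Big\langle f,\frac A{1-e^{-(t-r)A}}f\Big\rangle\le e^{m^2r}\Big\langle f,\Big(A+\frac1{t-r}\Big)f\Big\rangle .
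\end{equation}
If $\chi$ has Cameron--Martin norm $1/\sigma$ for a centred Gaussian field $\xi$, then
\begin{equation}\label{e:split}
\xi=N\chi+\xi',\qquad N\sim\mathrm N(0,\sigma^2)\text{ independent of }\xi'.
\end{equation}
For such $N$, and a bounded function $k$ on $\R$ with period $2\pi/b$ and mean zero, Fourier expansion of the periodised Gaussian density gives
\begin{equation}\label{e:damp}
|\E k(N)|\le Ce^{-\beta\sigma^2/2}\|k\| .
\end{equation}
The following capacity estimate provides a direction $\chi$ that is nearly constant around a given point and has nearly the largest possible $\sigma$. It does not use Theorem~\ref{t:hess}.

\begin{lemma}\label{l:cap}
For every $\kappa>0$ there is $\vartheta\in(0,1/2)$ with the following property. Let $\eps\ge0$, $0\le r<t\le1/16$, $\ell=\ell_r>0$, $L=\sqrt t/\ell$ and $1/\vartheta\le R\le L^\vartheta$. For each $x\in\Omega_\eps$ there is $\chi_0\colon\Omega_\eps\to[0,1]$, vanishing at distance more than $\sqrt t$ from $x$, such that, with $\sigma^{-2}=\cE_{r,t}(\chi_0)$,
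\[
M_\ell(1-\chi_0)(x)\le e^{-R},\qquad e^{-\beta\sigma^2/2}\le L^{\delta-2+\kappa},\qquad\sigma^2\le C\log L .
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\log(L/R)$ and $\chi_0(y)=1\wedge\big(\Lambda^{-1}\log_+(\sqrt t/|y-x|)\big)$. This equals one within distance $R\ell$ of $x$, which gives the first bound. Comparing sums with integrals,
\[
\avg{\chi_0,-\Delta^\eps\chi_0}\le(2\pi\Lambda+C)\Lambda^{-2},\qquad\int\chi_0^2\le Ct\Lambda^{-2}.
\]
Since $r\le t/L^2$, \eqref{e:energy} yields $\sigma^2\ge(1-o(1))\frac1{2\pi}\log L$ as $\vartheta\to0$. As $\beta/4\pi=2-\delta$, this is the second bound. Finally, \eqref{e:hk} and the Cauchy--Schwarz inequality give
\[
\tfrac14\le(p_{r/2}\chi_0)(x)^2\le\sigma^{-2}(c_t-c_r)(x,x)\le C\sigma^{-2}\log L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:average}]
It suffices to prove the bound with a fixed multiple of $\kappa$ in place of $\kappa$. Let $L=\ell_t/\ell\le1/\ell$. If $L\le\ell^{-\kappa}$, or if $\ell$ is bounded below, the claim follows from \eqref{e:xi} and the size bound on $F$. So assume that $\ell$ is small and $L>\ell^{-\kappa}$. Then $\ell_t=\sqrt t$, and Lemma~\ref{l:cap} applies with $R=(a+2)\log(1/\ell)$. Note that $e^{-R}\le\ell^aL^{-2}$.

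Write $\xi=\xi_{r,t}$. Both $\bar F$ and $F^c=F-\bar F$ satisfy the assumptions of the lemma up to a constant. We treat them separately.

For $F^c$, use \eqref{e:split} with $\chi=p_{r/4}\chi_0$, and let $\psi'=p_{(t-r)/4}\psi+\xi'$. Since $\sigma^2\le C\log L$, the variables $N$ and $\xi'$ satisfy the bound \eqref{e:xi}. Also $M_\ell(1-\chi)(x)\le Ce^{-R}$ by \eqref{e:hk}. Hence
\[
S_{r,t}F^c(\psi)=\E F^c(\psi'+N\chi)=\E F^c(\psi'+N)+O(e^{-R}\ell^{-\kappa}[\psi]).
\]
Given $\psi'$, the function $c\mapsto F^c(\psi'+c)$ is periodic, has mean zero, and is bounded by $C\ell^a[\psi']^n$. By \eqref{e:damp},
\[
|S_{r,t}F^c(\psi)|\le C\ell^{a-2\kappa}L^{\delta-2}[\psi]^{n+1}.
\]

For $\bar F$, let $\psi_1=p_{(t-2r)/4}\psi$, so that $|\partial\psi_1|\le Ct^{-1/2}\|\psi\|$. Let $\theta$ be a cutoff that equals one within distance $R\ell$ of $x$, vanishes beyond $2R\ell$, and has $|\partial\theta|\le C/(R\ell)$. Put $k=p_{r/4}\big(\theta\,(\psi_1-\psi_1(x))\big)$. Then $\|k\|\le2\|\psi\|$, and \eqref{e:energy} and \eqref{e:hk} give
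\[
\|k\|_\xi\le C\frac RL\|\psi\|,\qquad M_\ell\big(p_{(t-r)/4}\psi-\psi_1(x)-k\big)(x)\le Ce^{-R}\|\psi\| .
\]
As $\bar F$ is invariant under all constant shifts,
\[
S_{r,t}\bar F(\psi)=\E\bar F(\xi+k)+O(e^{-R}\ell^{-\kappa}[\psi]^2).
\]
The function $\lambda\mapsto\E\bar F(\xi+\lambda k)$ is even, so its derivative at zero vanishes. By \eqref{e:CM} with $j=2$,
\[
|\E\bar F(\xi+k)-\E\bar F(\xi)|\le CR^2L^{-2}\ell^{a-\kappa}[\psi]^{n+2}.
\]
Since $\E\bar F(\xi)=S_{r,t}\bar F(0)$ and $R^2\le C\ell^{-\kappa}$, the lemma follows.
\end{proof}

\appendix
\section{The Hessian of the renormalised potential}\label{a:hess}

Here we prove Theorem~\ref{t:hess}. Two ingredients are familiar. Separating charged from neutral terms, while tracking the leading cosine exactly, is the scheme of \cite{DH}. That the Hessian of a neutral term involves only differences of its arguments is used in \cite{BB,R}. Our argument evaluates the leading cosine at the conditional mean
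\[
u_t(\varphi)=\varphi-c_t\nabla v_t(\varphi)
\]
rather than at $\varphi$. This is the martingale of stochastic localisation; see \cite{BBD}. With this choice the gradient of $v_t$, which is large at rough fields, disappears from the error terms.

\subsection{A norm on bilinear forms}

Let $0<\eps\le\ell\le1/4$. For a bilinear form $K$, let $\|K\|_\ell$ be the least constant such that
\[
|K[f,g]|\le\|K\|_\ell\,\ell^{-2}\int|f|_\ell\,g_\ell^*\qquad\text{for all }f,g .
\]
If $K$ depends on $\varphi$, we also take the supremum over $\varphi$. The Markov operators $\PP_{s,t}$ contract this norm, and $\|K\|_{L\ell}\le L^2\|K\|_\ell$ for $L\ge1$. Note also that $|fg|_\ell\le|f|_\ell|g|_\ell$.

Choose a grid of lattice points $x_i$ with spacings comparable to $\ell$ and at most $\ell$. Let $(\theta_i)$ be the associated partition of unity by tent functions, and let $B_i$ be the ball of radius $3\ell$ around $x_i$. Then $|\theta_i|_\ell\le C\mathbf 1_{B_i}$.

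\begin{lemma}\label{l:neutral}
If $K$ is symmetric, then
\[
|K[f,g]-K[fg,1]|\le C\|K\|_\ell\int|\partial f|\,M_{4\ell}|\partial g| .
\]
\end{lemma}

\begin{proof}
By symmetry,
\[
K[fg,1]-K[f,g]=\frac12\iint K(x,y)(f(x)-f(y))(g(x)-g(y)).
\]
Insert $\sum_{i,j}\theta_i(x)\theta_j(y)=1$. In the $(i,j)$ term we may replace $f,g$ by $\tilde f,\tilde g$, obtained by subtracting their averages over $B_i$. Twice this term is
\[
K[\theta_i\tilde f\tilde g,\theta_j]-K[\theta_i\tilde f,\theta_j\tilde g]-K[\theta_j\tilde f,\theta_i\tilde g]+K[\theta_j\tilde f\tilde g,\theta_i].
\]
Let $n=1+|x_i-x_j|/\ell$, and let $B_{ij}$ be the ball of radius $(n+10)\ell$ around $x_i$. Summing differences along shortest lattice paths gives
\[
\int_{B_i\cup B_j}|\tilde f|_\ell\le Cn\ell\int_{B_{ij}}|\partial f|,\qquad\max_{B_i\cup B_j}|\tilde g|_\ell\le Cn\ell\max_{B_{ij}}|\partial g| .
\]
Each of the four terms is therefore at most
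\[
C\|K\|_\ell\,n^2e^{-n}\max_{B_{ij}}|\partial g|\int_{B_{ij}}|\partial f|\le C\|K\|_\ell\,n^2e^{-n/2}\int_{B_{ij}}|\partial f|\,M_{4\ell}|\partial g| .
\]
A given point lies in $B_{ij}$ for $O(n_0^4)$ pairs with $n\le n_0$. Summing over $i,j$ proves the claim.
\end{proof}

Write $H_t=\He v_t$ and $h_t=\|H_t\|_{\ell_t}$. The next lemma is the analogue of \eqref{e:damp} for the interacting semigroup.

\begin{lemma}\label{l:charged}
Let $L$ be large, $s\ge\eps^2$, $t=L^2s\le1/16$, $\ell=\sqrt s$ and $h_s\le L^{-5}$. Let $G$ be smooth and periodic. Suppose that, for some $x\in\Omega_\eps$, we have $|\avg{\nabla G(\varphi),g}|\le g^*_\ell(x)$ for all $\varphi,g$. Then, with $C$ independent of $L$,
\[
|\PP_{s,t}\avg{\nabla G,1}|\le CL^{3\delta/2-2}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cap} with $r=s$, $\kappa=\delta/2$ and $R=2\log L$, and let $\chi=p_{s/2}\chi_0$. By \eqref{e:hk},
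\[
(1-\chi)^*_\ell(x)\le CL^{-2},\qquad\chi^*_\ell\le C,\qquad\int|\chi|_\ell\le Ct .
\]
Hence $\sigma^2|H_s[\chi,\chi]|\le C(\log L)L^2h_s\le CL^{-2}$.

Decompose the Gaussian field of covariance $c_t-c_s$ as $N\chi+\zeta'$, as in \eqref{e:split}. Under the tilted measure that defines $\PP_{s,t}$ at $\varphi$, and given $\zeta'$, the variable $N$ has density proportional to $e^{-V}$, where
\[
V(y)=\frac{y^2}{2\sigma^2}+v_s(\varphi+\zeta'+y\chi),\qquad|\sigma^2V''-1|\le CL^{-2}.
\]
Let $y_0$ be the minimiser of $V$. Put $\varphi'=\varphi+\zeta'+y_0\chi$, and let $\pi$ be the conditional density of $N-y_0$. Then $\pi$ is within $CL^{-2}$ of the $\mathrm N(0,\sigma^2)$ density in $L^1$. It is unimodal with mode $0$, so $\int|y\pi'(y)|dy=1$.

We have $|G(\varphi'+y\chi)-G(\varphi'+y)|\le CL^{-2}|y|$ and $|\avg{\nabla G,1-\chi}|\le CL^{-2}$. Two integrations by parts give
\begin{align*}
\int\avg{\nabla G(\varphi'+y\chi),1}\pi(y)\,dy&=-\int G(\varphi'+y\chi)\pi'(y)\,dy+O(L^{-2})\\
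&=\int\partial_yG(\varphi'+y)\,\pi(y)\,dy+O(L^{-2}).
\end{align*}
The function $\partial_yG(\varphi'+y)$ is periodic, has mean zero, and is bounded by one. Replace $\pi$ by the Gaussian density, apply \eqref{e:damp}, and average over $\zeta'$.
\end{proof}

\subsection{Induction over scales: proof of Theorem~\ref{t:hess}}

Write $H_t=H^{(1)}_t+H_t^{(2)}$, where
\[
H^{(1)}_t[f,g]=-2\beta z_t\int\cos(bu_t)fg,\qquad\rho_t=\|H^{(2)}_t\|_{\ell_t}.
\]
Then $\rho_0=0$, and $h_t\le C\ell_t^\delta+\rho_t$ by \eqref{e:zt}. The form $H^{(2)}_t(\varphi)$ is continuous in $(t,\varphi)$ and periodic in each coordinate of $\varphi$. So $\rho_t$ is continuous in $t$.

\medskip\noindent\emph{Step 1: the error terms.}
With $\ell=\ell_t$, the bounds \eqref{e:hk} and $\int_0^t\ell_r^{-1}dr\le2\ell$ imply
\begin{equation}\label{e:cH}
|\dot c_tH_tg|_\ell\le C\ell^{-2}h_t\,g^*_\ell,\qquad|c_tH_tg|\le Ch_t\,g_\ell^* .
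\end{equation}
Differentiating \eqref{e:polch} gives
\[
(\partial_t-\LL_t)\nabla v_t=0,\qquad(\partial_t-\LL_t)H_t=-H_t\dot c_tH_t .
\]
Since $\LL_t\varphi=-\dot c_t\nabla v_t$, we also have $(\partial_t-\LL_t)u_t=0$. As $\partial_tz_t=-\frac\beta2\dot c_t(x,x)z_t$, it follows that
\[
(\partial_t-\LL_t)\big(z_t\cos(bu_t(x))\big)=\frac\beta2z_t\cos(bu_t(x))\Big((1-c_tH_t)\dot c_t(1-H_tc_t)-\dot c_t\Big)(x,x).
\]
The last factor equals $-2k(x)+(c_tH_tk)(x)$, where $k(y)=(c_tH_t\dot c_t(y,\cdot))(x)$. Applying the second bound in \eqref{e:cH} to $\dot c_t(y,\cdot)$ and to its differences in $y$ gives $|k|_\ell\le C\ell^{-2}h_t$. So this factor is at most $C\ell^{-2}(h_t+h_t^2)$. Using the first bound in \eqref{e:cH} for $H_t\dot c_tH_t$, we obtain
\begin{equation}\label{e:source}
\|(\partial_t-\LL_t)H_t^{(2)}\|_{\ell_t}\le C\ell_t^{-2}\big(h_t^2+\ell_t^\delta h_t\big).
\end{equation}

Let $t_*\le T$ be maximal such that $\rho_t\le\ell_t^\delta$ on $[0,t_*]$. Then $h_t\le C\ell_t^\delta$ on this interval. By \eqref{e:semigroup},
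\[
H^{(2)}_t=\PP_{s,t}H^{(2)}_s+\int_s^t\PP_{r,t}(\partial_r-\LL_r)H_r^{(2)}\,dr .
\]
Let $L\ge4$, to be fixed below. By \eqref{e:source},
\begin{equation}\label{e:step}
\rho_t\le\|\PP_{s,t}H^{(2)}_s\|_{\ell_t}+C_L\ell_t^{2\delta}\qquad\text{if }s\le t\le t_*\text{ and }\ell_t\le L\ell_s .
\end{equation}
If $t\le L^2\eps^2$, we take $s=0$, and the first term vanishes.

\medskip\noindent\emph{Step 2: the linear term.}
Now let $L^2\eps^2<t\le t_*$, $s=t/L^2$ and $\ell=\sqrt s$. We take $T$ so small, depending on $L$, that $h_s\le L^{-5}$. Fix $\varphi$ and let $K=\PP_{s,t}H^{(2)}_s(\varphi)$. This form is symmetric and $\|K\|_\ell\le\rho_s$.

For any $f$, the function $G_i=\avg{\nabla v_s+2bz_s\sin(bu_s),\theta_if}$ is periodic, and
\[
\avg{\nabla G_i,g}=H^{(2)}_s[\theta_if,g]+H^{(1)}_s[\theta_if,c_sH_sg].
\]
Put $a_i=\ell^{-2}\int_{B_i}|f|_\ell$. The first term is at most $C\rho_sa_i\,g_\ell^*(x_i)$. By \eqref{e:cH}, the second is at most $C\ell^{2\delta}a_i\,g^*_\ell(x_i)$. Apply Lemma~\ref{l:charged} to the appropriate multiple of $G_i$ and sum over $i$. This gives
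\[
|K[f,1]|\le C\big(L^{3\delta/2-2}\rho_s+\ell^{2\delta}\big)\ell^{-2}\int|f|_\ell .
\]
We use this with $fg$ in place of $f$. Since $\int|\partial f|M_{4\ell}|\partial g|\le(L\ell)^{-2}\int|f|_{L\ell}\,g^*_{L\ell}$, Lemma~\ref{l:neutral} then yields
\begin{equation}\label{e:linear}
\|K\|_{L\ell}\le CL^{3\delta/2}\rho_s+CL^2\ell^{2\delta},
\end{equation}
with $C$ independent of $L$.

\medskip\noindent\emph{Step 3: proof of \eqref{e:hess}.}
Fix $L$ so large that Lemma~\ref{l:charged} applies and $CL^{3\delta/2}\le\frac12L^{2\delta}$ in \eqref{e:linear}. By \eqref{e:step} and \eqref{e:linear}, the finite number $\bar\rho=\sup_{t\le t_*}\ell_t^{-2\delta}\rho_t$ satisfies $\bar\rho\le\frac12\bar\rho+C_L$. Hence
\[
\rho_t\le2C_L\ell_t^{2\delta}\le\tfrac12\ell_t^\delta\qquad\text{on }[0,t_*],
\]
provided that $T$ is small. By continuity $t_*=T$. Thus $h_t\le C\ell_t^\delta$ for $t\le T$, which is \eqref{e:hess}.

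\medskip\noindent\emph{Step 4: proof of \eqref{e:stab}.}
Let $\ell=\sqrt t\ge\eps$. The periodic function $c\mapsto v_t(\varphi+c)$ has second derivative at most $C\ell^{\delta-2}$ in absolute value. Hence $|v_t-\bar v_t|\le C\ell^{\delta-2}$. The function $\bar v_t$ is even, and its Hessian annihilates constants and has norm at most $h_t$. Taylor's formula and Lemma~\ref{l:neutral} give
\[
|\bar v_t(\varphi)-\bar v_t(0)|\le C\ell^\delta\int(M_{4\ell}|\partial\varphi|)^2 .
\]
By the Sobolev inequality on boxes of side comparable to $\ell$,
\[
\int(M_{4\ell}|\partial\varphi|)^2\le C\ell^2\sum_i\max_{B_i}|\partial\varphi|^2\le C\sum_{k=0}^2\ell^{2k}\int|\partial^{k+1}\varphi|^2\le C\avg{\varphi,A(1+tA)^2\varphi}.
\]
This proves \eqref{e:stab}.\qed

\end{document}
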